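\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\qed}{\hfill$\Box$\bigskip}

\begin{document}

\begin{center}
{\Large Fourier's Law for an Anharmonic Crystal\\[1mm]
with Heat Reservoirs Only on its Surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study a bar of anharmonic oscillators, of arbitrary fixed thickness, whose interior obeys Newton's equations. The ends are held at two arbitrary temperatures. The side wall is modelled by reservoirs whose temperatures are adjusted so that no mean heat flows through it. As the length tends to infinity we prove Fourier's law, with a finite and strictly positive conductivity given by the Green-Kubo formula. We also show that the stationary state of the whole bar approaches a local Gibbs measure in total variation. The proof rests on estimates for a very degenerate diffusion which are uniform in the volume. They also give upper and lower bounds, independent of the area, on the heat flux per unit area through a plate.
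\end{abstract}

\section{Introduction}

We study the flow of heat through a crystal of anharmonic oscillators which is Hamiltonian in its interior and touches heat reservoirs only at its surface. At fixed size, the stationary state of such a system is known to exist and to be unique \cite{EPR1,EPR2,RT2,CEHR}. Looking for a substitute for the Gibbs formula, Rey-Bellet and Thomas \cite{RT1} determined its logarithmic asymptotics at low temperature for a chain. The main questions of the subject concern large size \cite{BLR}. Is the stationary state one of local equilibrium, and does its current obey Fourier's law? We answer both questions for a long bar whose side wall is insulating in the mean. Neither the anharmonicity nor the temperature difference is assumed small.

The model is the following. Let $\Gamma$ be a finite connected graph and let $\Lambda=\{1,\dots,W\}\times\Gamma$. A site $x=(i,y)$ has height $i$ and lies in the column $y$, whose base is $b_y=(1,y)$. Its neighbors are the sites $(i\pm1,y)$ and $(i,y')$, $y'\sim y$, of $\Lambda$. With $p_x,q_x\in\mathbb R$, the Hamiltonian is
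\begin{equation}
H=\sum_x\Big(\frac{p_x^2}{2}+U(q_x)\Big)+\sum_{x\sim x'}V(q_x-q_{x'}),
\end{equation}
each edge being counted once. The sites $b$ of a set $B\subset\Lambda$ are coupled, with strength $\gamma>0$, to Langevin reservoirs at temperatures $T_b$:
\begin{equation}\label{sde}
dq_x=p_x\,dt,\qquad
dp_x=-\partial_{q_x}H\,dt+{\bf 1}_B(x)\big(-\gamma p_x\,dt+\sqrt{2\gamma T_x}\,dw_x\big).
\end{equation}
The $w_x$ are independent Wiener processes. Our first condition concerns the potentials.

\begin{itemize}
\item {\bf A1} $U$ and $V$ are smooth and even, they vanish at $0$, and for some $a\in[0,\frac12)$ and $c,C>0$,
\[
c\le U''\le C(1+U)^{2a},\qquad c(1+V)^{2a}\le V''\le C(1+V)^{2a}.
\]
\end{itemize}

\begin{remark}{\rm
Condition {\bf A1} holds for even polynomials vanishing at $0$ with $U'',V''>0$ and $\deg U\le\deg V$. An example is a crystal with Fermi-Pasta-Ulam springs $V=r^2+r^4$ and pinning $U=q^2$ or $U=q^2+q^4$. The inequality between the degrees is the one used at fixed size in \cite{RT2,CEHR}.}
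\end{remark}

The second condition concerns the geometry and the reservoirs.

\begin{itemize}
\item {\bf A2} Every ball of radius $R\ge1$ in $\Gamma$ has at most $DR^2$ points. The set $B$ contains the face $\{1\}\times\Gamma$, and all $T_b$ lie in an interval $[T_-,T_+]\subset(0,\infty)$.
\end{itemize}

From now on $c,C$ denote positive constants which depend only on $U,V,W,D,\gamma,T_\pm$, and never on the size of $\Gamma$. Under these conditions \eqref{sde} has a unique invariant probability measure $\mu$ (Proposition \ref{moments}). The mean heat flow from reservoir $b$ into the crystal, and the entropy production, are
\begin{equation}
\Phi_b=\gamma\big(T_b-\mu(p_b^2)\big),\qquad \Sigma=-\sum_{b\in B}\frac{\Phi_b}{T_b}.
\end{equation}

By a {\em bar} we mean $\Lambda=I\times\Omega$, where $I\subset\mathbb Z$ is an interval and $\Omega=\{1,\dots,W\}^{d-1}$, $d\ge2$. The reservoirs act on $B=I\times S$, where $S\subset\Omega$ is a fixed set containing the face $\{\alpha\in\Omega:\alpha_1=1\}$. The cases of interest are one face and the whole boundary of $\Omega$. A bar is of the form above, with $\Gamma=I\times\{1,\dots,W\}^{d-2}$. Let $\HH_n$ be the energy of the section $\{n\}\times\Omega$, each spring being shared equally between its two ends. The current from section $n$ to section $n+1$ is
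\begin{equation}
J_n=\frac12\sum_{\alpha\in\Omega}(p_{n,\alpha}+p_{n+1,\alpha})\,V'(q_{n,\alpha}-q_{n+1,\alpha}).
\end{equation}
We write $\theta_n$ for the temperature of the reservoir at $(n,1,\dots,1)$.

Let $I=[1,L]$. A profile $(T_b)$ is {\em self-consistent} if it equals $T_{\rm L}$ in section $1$, equals $T_{\rm R}$ in section $L$, and satisfies $\Phi_b=0$ for every other reservoir. No mean heat then crosses the side wall at any point, and $J=\mu(J_n)$ does not depend on $n$. We denote by $\langle\cdot\rangle_T$ the expectation for the stationary process in which all reservoirs have temperature $T$, in the limit $I\uparrow\mathbb Z$.

\begin{theorem}\label{main}
Assume {\bf A1}, and fix $d$, $W$, $S$ and $\gamma$.
\begin{enumerate}
\item[(i)] The Green-Kubo expression
\begin{equation}\label{gk}
\kappa(T)=\frac1{T^2}\sum_{m\in\mathbb Z}\int_0^\infty\langle J_m(0)J_0(s)\rangle_T\,ds
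\end{equation}
converges absolutely. It is continuous and strictly positive for $T>0$.
\item[(ii)] Let $T_{\rm L},T_{\rm R}\in(T_-,T_+)$, where $0<T_-<T_+<\infty$. For all large $L$ there is a self-consistent profile with values in $[T_-,T_+]$.
\item[(iii)] Let $T(u)$ solve $(\kappa(T)T')'=0$ on $[0,1]$, with $T(0)=T_{\rm L}$ and $T(1)=T_{\rm R}$. For every choice of profiles as in (ii), as $L\to\infty$,
\begin{equation}\label{fourier}
LJ\to\int_{T_{\rm R}}^{T_{\rm L}}\kappa(T)\,dT,\qquad
\max_{n,\alpha}\Big(|\theta_n-T(n/L)|+|\mu(p_{n,\alpha}^2)-T(n/L)|\Big)\to0 .
\end{equation}
Moreover, for every $\epsilon>0$,
\begin{equation}\label{tv}
\|\mu-\nu\|_{TV}=O(L^{-1/2+\epsilon}),\qquad\text{where}\quad
\nu\propto\exp\Big(-\sum_{n=1}^L\frac{\HH_n}{\theta_n}\Big)\,dp\,dq .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}{\rm
Self-consistent reservoirs were introduced by Bolsterli, Rich and Visscher \cite{BRV}, who attached one to every site. In that setting Bonetto, Lebowitz and Lukkarinen \cite{BLL} proved Fourier's law for harmonic crystals. With Olla \cite{BLLO} they considered asymptotically quadratic potentials, again with a reservoir at every site. They constructed self-consistent profiles, bounded the conductivity from above, and conjectured that in linear response it converges to the Green-Kubo value. In Theorem \ref{main} the noise may be confined to one face of an arbitrarily thick bar. The Dirichlet form of the reservoirs then says nothing directly about the interior, and this is the difficulty we have to overcome.}
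\end{remark}

\begin{remark}{\rm
Theorem \ref{main} does not settle the problem in which reservoirs act at the two ends only. The wall takes part in the scattering of phonons, harmonic potentials are allowed, and we prove nothing about $\kappa$ as $W\to\infty$. We do not claim that the self-consistent profile is unique, and we do not treat profiles which leave every compact interval as $L\to\infty$.}
\end{remark}

The proof starts from estimates which hold for arbitrary reservoir temperatures, in plates as well as in bars. Define the Dirichlet form of the profile by
\begin{equation}\label{dirichlet}
\DD=\sum_{y\sim y'}(T_{b_y}-T_{b_{y'}})^2+\sum_{b=(i,y)\in B}(T_b-T_{b_y})^2,
\end{equation}
and let $H_y$ be the energy of the column $y$.

\begin{theorem}\label{uniform}
Under {\bf A1} and {\bf A2},
\begin{equation}\label{unif}
\max_y\mu(e^{cH_y})\le C,\qquad c\,\DD\le\Sigma\le C\,\DD .
\end{equation}
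In particular, consider a plate with $W\ge2$ and $B=\{1,W\}\times\Gamma$, whose faces are held at temperatures $T_1>T_W$. The total heat flux $J$ through it satisfies
\begin{equation}\label{plate}
c\,(T_1-T_W)\le J/|\Gamma|\le C\,(T_1-T_W).
\end{equation}
\end{theorem}

\begin{remark}{\rm
No self-consistency is involved in \eqref{plate}. Strict positivity of the entropy production at fixed size is due to \cite{EPR2,MNV}. Estimates with explicit dependence on the length of a chain appear in \cite{Me,Lu}, for an anharmonicity which vanishes as the length grows. Two ideas are borrowed in our proof. The quadratic form of Section \ref{secform} is a version of Villani's hierarchy \cite{Vi}, here with coefficients which depend on the local energy. The use of energies on all spatial scales in Section \ref{secmom} goes back to Fritz and Dobrushin \cite{FD}.}
\end{remark}

In Section \ref{sec2} we construct a Liapunov function and a quadratic form, both built from local terms. In Section \ref{sec3} we use them to bound the Fisher information of $\mu$ in all directions by the entropy production, and we prove Theorem \ref{uniform}. Section \ref{sec4} determines the current in a long bar for any slowly varying profile. In Section \ref{sec5} we show that $\kappa>0$, construct self-consistent profiles and finish the proof of Theorem \ref{main}.

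\section{Dissipation and hypocoercivity}\label{sec2}

In this section we show that friction and noise on one face control the energy and the gradients throughout the crystal. In both cases the control passes from one layer to the next because $V''>0$. Conditions {\bf A1} and {\bf A2} are assumed throughout.

\subsection{Dissipation of energy through the surface}

Write $F_x=-\partial_{q_x}H$ and $\partial_b=\partial_{p_b}$. The generator of \eqref{sde} is
\[
\LL=X+\gamma\sum_{b\in B}(T_b\partial_b^2-p_b\partial_b),\qquad X=\sum_x(p_x\partial_{q_x}+F_x\partial_{p_x}).
\]
Integrating {\bf A1}, we find that $U$ and $V$ grow at most polynomially, that $U\ge cq^2$, and that
\[
|U'|\le C(1+U)^{\frac12+a},\qquad |V'|\le C(1+V)^{\frac12+a},\qquad |r|\le C(1+V(r))^{\frac12-a}.
\]
We have $XH_y=-\sum_{y'\sim y}j_{yy'}$, where $j_{yy'}=\frac12\sum_i(p_{i,y}+p_{i,y'})V'(q_{i,y}-q_{i,y'})$.

Let $\pi$ be the symmetric stochastic matrix on $\Gamma$ whose off-diagonal entries are $1/D$ for neighbors and $0$ otherwise. Its diagonal entries are at least $1/D$. We put
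\[
e_y=1+\sum_{y'}\pi(y,y')H_{y'},\qquad e_y^+=\sum_{\dist(y,y')\le1}e_{y'} .
\]
A {\em weight} is a positive function $\phi$ on $\Gamma$ with $\phi_y\le16\phi_{y'}$ for $y\sim y'$. We set $|\nabla\phi|_y=\max_{\dist(y,y')\le2}|\phi_{y'}-\phi_y|$. Summation by parts gives
\begin{equation}\label{balance}
\LL\sum_y\phi_ye_y=\gamma\sum_{b=(i,y)\in B}(\pi\phi)_y(T_b-p_b^2)+O\Big(\sum_y|\nabla\phi|_ye_y^{1+a}\Big).
\end{equation}
We call a family of smooth functions $(A_y)$ {\em local} if $A_y$ depends only on columns within distance $2$ of $y$, and if $|A_y|\le Ce_y$ and $|\nabla_pA_y|\le C\sqrt{e_y}$.

\begin{lemma}\label{liap}
There is a local family $\hat e_y$, with $e_y/2\le\hat e_y\le2e_y$, such that for every weight $\phi$,
\begin{equation}\label{drift}
\LL\sum_y\phi_y\hat e_y\le-c\sum_y\phi_ye_y+C\sum_y\phi_y+C\sum_y|\nabla\phi|_ye_y^{1+a}.
\end{equation}
\end{lemma}

\pf Put $E=\sum_y\phi_ye_y$ and $\KK_i=\sum_y\phi_y\sum_{l\le i}p_{l,y}^2$. We first show that for every $i\le W$ and $\delta>0$ there is a local family $A_y$, independent of $\phi$, such that
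\begin{equation}\label{obs}
\LL\sum_y\phi_yA_y\ge\KK_i-\delta E-C_\delta\KK_1 .
\end{equation}
Fix $x=(i,y)$ and $x'=(i+1,y)$. Write $p,p',F,e,e^+$ for $p_x,p_{x'},F_x,e_y,e_y^+$, and let $r=q_{x'}-q_x$. Let $k$ be the sum of the squared momenta of height at most $i$ in the columns within distance $1$ of $y$. Then
\begin{gather*}
|F_x|+|F_{x'}|\le Ce^{\frac12+a},\qquad XF=V''(r)p'+O(e^{2a}\sqrt k),\\
|\LL e^s|\le C_se^{s-\frac12+a}\sqrt{e^+},\qquad|\partial_be^s|\le C_se^{s-1}|p_b|\qquad(s\in\mathbb R).
\end{gather*}
With $z=\delta e^{\frac12-a}$, consider
\[
M_1=pFe^{-2a},\qquad M_2=p'Fe^{-2a},\qquad M_3=p'z\arctan(r/z).
\]
These are local families, and the bounds above give
\begin{align*}
\LL M_1&=F^2e^{-2a}+O(\sqrt{ke^+}),\\
\LL M_2&=V''(r)e^{-2a}p'^2+O\big((\sqrt k+|F|e^{-a})\sqrt{e^+}\big),\\
\LL M_3&=(1+r^2/z^2)^{-1}p'^2+O(\sqrt{ke^+}+\delta e^+).
\end{align*}
If $|r|\le z$, the coefficient of $p'^2$ in the last line is at least $\frac12$. If $|r|\ge z$, then $V''(r)\ge c_\delta e^{2a}$. By Young's inequality,
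\[
\LL(2M_3+c_\delta^{-1}M_2)\ge p'^2-C\delta e^+-C_\delta(k+F^2e^{-2a}).
\]
Adding $C_\delta M_1$ removes the last term, at the price of $\delta e^+$ and a multiple of $k$. We sum over $y$ and rename $\delta$. This gives a local family $A'_y$ with $\LL\sum\phi_yA_y'\ge\KK_{i+1}-\delta E-C_\delta\KK_i$. Now add $C_\delta$ times the family \eqref{obs} for $i$, taken with $\delta/C_\delta$ in place of $\delta$. The result is \eqref{obs} for $i+1$, with $2\delta$. The case $i=1$ is trivial, so \eqref{obs} holds for all $i$.

The potential energy is controlled by the local family $v_y=\sum_iq_{i,y}p_{i,y}$. Convexity gives $qU'(q)\ge U(q)$ and $rV'(r)\ge V(r)$. Also $|q_x||V'(q_x-q_{x'})|\le Ce_y^{1+a}$ for $x$ in column $y$ and $x'\sim x$. Hence
\[
\LL\sum_y\phi_yv_y\le-c_1E+C_1\KK_W+C\sum_y\phi_y+C\sum_y|\nabla\phi|_ye_y^{1+a}.
\]
Take $A_y$ from \eqref{obs} with $i=W$ and $\delta=c_1/(2C_1)$, and let $\hat e_y=e_y+\eta(v_y-C_1A_y)$. For small $\eta$, the remaining multiple of $\KK_1$ is absorbed by the friction term in \eqref{balance}. \qed

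\subsection{Bounds on the local energy}\label{secmom}

At high energy the last term of \eqref{drift} is larger than the dissipation. We compensate for it by passing to a wider weight. Put $\lambda=4(1-a)$, so that $2<\lambda\le4$ and $a<1/\lambda$. Fix $y_0\in\Gamma$. For $R\ge1$, the weight $\phi^R_y=(1+\dist(y,y_0)/R)^{-\lambda}$ satisfies
\begin{equation}\label{weights}
\sum_y\phi^R_y\le CR^2,\qquad \sum_y|\nabla\phi^R|_ye_y^{1+a}\le\frac CR\Big(\sum_y\phi_y^Re_y\Big)^{1+1/\lambda},
\end{equation}
because $|\nabla\phi^R|\le CR^{-1}(\phi^R)^{1+1/\lambda}$. With $\epsilon_0=(\lambda-2)/3$, define
\[
E_R=\sum_y\phi^R_y\hat e_y,\qquad\Psi_R=\exp\big(\vartheta(1-R^{-\epsilon_0})E_R-R^{2+\epsilon_0}\big),\qquad\Psi=\sum_{R=R_0,2R_0,4R_0,\dots}\Psi_R .
\]

\begin{proposition}\label{moments}
For suitable constants $\vartheta,R_0>0$ we have $\LL\Psi\le-\Psi_{R_0}+C$. The process \eqref{sde} has a unique invariant probability measure $\mu$. Its density $\rho$ is smooth and strictly positive, and $\mu(\exp(ce_y))\le C$ for all $y$.
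\end{proposition}

\pf We have $\sum_b(\partial_bE_R)^2\le CE_R$. For small $\vartheta$, Lemma \ref{liap} and \eqref{weights} therefore give
\[
\LL\Psi_R\le\big(-cE_R+CR^2+CR^{-1}E_R^{1+1/\lambda}\big)\Psi_R .
\]
Choose $C_2$ large, $c_2$ small, and then $R_0$ large. At a given point of phase space, each $R$ falls into one of three cases.
\begin{enumerate}
\item[(a)] $E_R\le C_2R^2$. Then $\Psi_R$ and $\LL\Psi_R$ are at most $CR^2\exp(CR^2-R^{2+\epsilon_0})$, which is summable.
\item[(b)] $C_2R^2<E_R\le c_2R^\lambda$. Then $\LL\Psi_R\le-2\Psi_R$.
\item[(c)] $E_R>c_2R^\lambda$. Since $E_{2R}\ge E_R$,
\[
\log(\Psi_{2R}/\Psi_R)\ge cR^{-\epsilon_0}E_R-CR^{2+\epsilon_0}\ge cE_R^{1-\epsilon_0/\lambda}.
\]
Hence $\Psi_R<\Psi_{2R}$ and $\LL\Psi_R\le\Psi_{2R}/R$.
\end{enumerate}
The largest term $M=\max_R\Psi_R$ thus belongs to case (a) or (b). The terms of case (c) contribute at most $2M/R_0\le M$ to $\LL\Psi$. It follows that $\LL\Psi\le-M+C\le-\Psi_{R_0}+C$.

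The function $\Psi_{R_0}\ge c\exp(ce_{y_0})$ has compact sublevel sets. So the process does not explode, and the Krylov-Bogoliubov argument gives an invariant measure with $\mu(\Psi_{R_0})\le C$.

By \cite{CEHR}, if the interaction is non-degenerate and the reservoirs control the network, then the parabolic H\"ormander condition holds, there is at most one invariant measure, and it has a smooth density. Non-degeneracy follows from $V''>0$. Control means that every site can be reached from $B$ by repeatedly adding a site which is the only unreached neighbor of a reached site. Here this can be done layer by layer. By uniqueness the moment bound holds for every $y_0$.

Suppose that $\rho$ vanishes somewhere. The stationary equation gives $(\gamma\sum T_b\partial_b^2+\gamma\sum p_b\partial_b-X)\rho\le0$. By the strong maximum principle \cite{SV}, $\rho$ vanishes along every trajectory, issued from that point, of the reversed Hamiltonian system with arbitrary forces on $B$. This system is controllable, by the argument used for chains in \cite{EPR2,RT1}. Indeed, prescribe any smooth motion of the layer $i=W$. Since $V'$ is a diffeomorphism, the equations of layer $i$ determine the motion of layer $i-1$, and those of layer $1$ determine the forces. The state is then a function of the derivatives of order at most $2W-1$ of the prescribed motion. Every state occurs in this way, and these derivatives can be chosen freely at two different times. Thus $\rho\equiv0$, which is absurd. \qed

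\subsection{A quadratic form for gradients}\label{secform}

Gradients $\zeta=(\zeta^p_x,\zeta^q_x)_{x\in\Lambda}$ will satisfy linear equations involving the matrix
\begin{equation}\label{A}
(A\zeta)^p_x=\zeta^q_x+g_x\zeta^p_x,\qquad(A\zeta)^q_x=-\sum_{x'}(\partial_{q_x}\partial_{q_{x'}}H)\,\zeta^p_{x'},
\end{equation}
where $|g_x|\le C$. Define
\[
Z_y=\sum_{y'}(1+\dist(y,y'))^{-\lambda}e_{y'} .
\]
Then $Z_y\ge e_y$, and $Z_y\le16Z_{y'}$ for $y\sim y'$. By \eqref{balance} and \eqref{weights}, $|\LL Z_y|\le CZ_y^2$ and $\sum_b(\partial_bZ_y)^2\le CZ_y$.

To avoid questions of integrability we add a cutoff. For $\bar H\ge|\Lambda|$, let $\tau=(1-H/\bar H)^{-1}$ on $\{H<\bar H\}$. In time-dependent problems we add $(t-1)^{-1}$ to $\tau$ and require $t>1$. In both cases $\tilde Z_y=Z_y+\tau$ satisfies
\begin{equation}\label{Zder}
|(\partial_t+\LL)\tilde Z_y^{-s}|\le C_s\tilde Z_y^{2-s}\qquad(s>0).
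\end{equation}

In the column $y$, number the components by $\zeta_{2i-1}=\zeta^p_{i,y}$ and $\zeta_{2i}=\zeta^q_{i,y}$. For small $\delta>0$ and $1\le j\le2W$, put
\[
\varepsilon=\varepsilon_y=\delta\tilde Z_y^{-4},\qquad\omega_j=\varepsilon^{2W-j+1/2},\qquad\xi_j=\omega_1\cdots\omega_{j-1}\zeta_j,
\]
\begin{equation}
Q_y(\zeta)=\sum_{j<2W}\omega_j\xi_j\xi_{j+1}+\varepsilon^{1/4}\sum_{j\le2W}\omega_j\xi_j^2,\qquad Q=\sum_yQ_y .
\end{equation}
Outside the domain of $\tau$ we set $\varepsilon=0$. The coefficients of $Q$ are then of class $C^2$, with compact support in phase space. We write $Q(\cdot,\cdot)$ for the bilinear form, and $\dot Q$ for the form obtained by applying $\partial_t+\LL$ to the coefficients of $Q$. We denote by $\zeta_y,\xi_y$ the components in column $y$. With $N=16W^2$ we have, on the domain of $\tau$,
\begin{equation}\label{xizeta}
|\xi_y|^2\ge c_\delta\tilde Z_y^{-N}|\zeta_y|^2 .
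\end{equation}

\begin{lemma}\label{form}
For all small $\delta$ we have $0\le Q_y(\zeta)\le2\varepsilon_y^{1/2}|\xi_y|^2$ and
\begin{equation}\label{coercive}
2Q(\zeta,A\zeta)-\dot Q(\zeta)\ge c|\xi|^2-C\sum_y(\zeta^p_{b_y})^2,
\end{equation}
with $c,C$ independent of $\delta$ and $\bar H$.
\end{lemma}

\pf We have $\omega_j\le\varepsilon^{1/2}$ and $\omega_j=\varepsilon\omega_{j+1}$. Hence $2\omega_j|\xi_j\xi_{j+1}|\le\varepsilon^{1/2}(\omega_j\xi_j^2+\omega_{j+1}\xi_{j+1}^2)$, which gives the bounds on $Q_y$.

By \eqref{A}, $(A\zeta)_j$ equals $a_j\zeta_{j+1}$ plus a combination, with coefficients $O(Z_y)$, of components of index at most $j$ in the column $y$ and its neighbors. For $j<2W$ the coefficient $a_j$ is $1$ or a value of $V''$, so $c\le a_j\le CZ_y$. We have $a_{2W}=0$. Let $\Xi$ be the norm of $\xi$ restricted to these columns. Neighboring values of $\varepsilon$ are comparable, and so
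\[
\omega_1\cdots\omega_{j-1}(A\zeta)_j=a_j\omega_j^{-1}\xi_{j+1}+O(Z_y\Xi).
\]
In $2Q_y(\zeta,A\zeta)$, the $j$-th mixed term contributes
\[
a_j\xi_{j+1}^2+\varepsilon a_{j+1}\xi_j\xi_{j+2}+O(\varepsilon^{1/2}Z_y\Xi^2),
\]
and the diagonal terms contribute $O(\varepsilon^{1/4}Z_y\Xi^2)$. By \eqref{Zder}, $\dot Q_y=O(\varepsilon^{1/2}\tilde Z_y^2\Xi^2)$. Since $\varepsilon^{1/4}\tilde Z_y=\delta^{1/4}$, we obtain
\[
2Q_y(\zeta,A\zeta)-\dot Q_y(\zeta)\ge c\sum_{j\ge2}\xi_j^2-C\delta^{1/4}\Xi^2 .
\]
Now sum over $y$ and use $\xi_1=\zeta^p_{b_y}$. \qed

\section{Entropy production and Fisher information}\label{sec3}

The entropy production is a Fisher information in the momenta on which the reservoirs act \cite{EPR2,MNV}. We recall the proof of this fact, and then use Lemma \ref{form} to reach the other variables. Put $\sigma_b=\partial_b\log\rho+p_b/T_b$.

\begin{lemma}\label{ep}
$\Sigma=\gamma\sum_bT_b\,\mu(\sigma_b^2)$.
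\end{lemma}

\pf Let $h_n(\rho)=\rho\log\rho-\rho$ for $\rho\le n$, continued affinely for $\rho>n$. The function $h_n(\rho)$ is Lebesgue integrable, because $\mu$ has second moments. Let $\LL^\dagger$ be the formal adjoint of $\LL$. From $\LL^\dagger\rho=0$ we get
\[
\LL^\dagger h_n(\rho)=\gamma\sum_b\Big(T_b\frac{(\partial_b\rho)^2}\rho{\bf 1}_{\rho<n}-\min(\rho,n)\Big).
\]
Integrate against $\psi(H/\bar H)$, where from now on $\psi$ is a smooth function with $0\le\psi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The function $\LL\psi(H/\bar H)$ is uniformly bounded and vanishes on $\{H\le\bar H\}$. Letting $\bar H\to\infty$ and then $n\to\infty$, we find $\sum_bT_b\mu((\partial_b\log\rho)^2)=|B|$. It remains to expand $\sigma_b^2$ and use $\mu(p_b\partial_b\log\rho)=-1$. \qed

Integration by parts now gives, for $f$ and $\partial_bf$ of polynomial growth,
\begin{equation}\label{ibp}
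\mu(p_bf)=T_b\,\mu(\partial_bf)+T_b\,\mu(f\sigma_b).
\end{equation}
Let $\beta_y=1/T_{b_y}$, and write $\beta_x=\beta_y$ for $x$ in column $y$. We compare $\rho$ with a local Gibbs density by setting
\[
G=\sum_y\beta_yH_y,\qquad s=\nabla(\log\rho+G).
\]

\begin{proposition}\label{fisher}
We have $\sum_y\mu(Z_y^{-N}|s_y|^2)\le C\,\Sigma$ and $c\,\DD\le\Sigma\le C\,\DD$.
\end{proposition}

\pf Let $\DD_1$ and $\DD_2$ be the two sums in \eqref{dirichlet}.

{\em Step 1: $\DD_1\le C\Sigma$.} Let $b,b'$ be neighboring bases, and let $f=XF_{b'}-\gamma F_{b'}$. Then $\LL(p_bF_{b'})=F_bF_{b'}+p_bf$ and $\partial_bf=V''(q_b-q_{b'})$. By stationarity, \eqref{ibp} and Proposition \ref{moments},
\[
\mu(F_bF_{b'})=-T_b\,\mu\big(V''(q_b-q_{b'})\big)+O\big(\mu(\sigma_b^2)^{1/2}\big).
\]
Exchange $b$ and $b'$ and subtract. Since $V''\ge c$, we get $(T_b-T_{b'})^2\le C\mu(\sigma_b^2+\sigma_{b'}^2)$. Lemma \ref{ep} gives the claim.

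{\em Step 2: the Fisher information.} A computation shows that $\LL^\dagger e^{-G}=\RR e^{-G}$, where
\begin{equation}\label{source}
\RR=\sum_{y\sim y'}(\beta_{y'}-\beta_y)j_{yy'}+\gamma\sum_b(T_b\beta_b-1)(\beta_bp_b^2-1).
\end{equation}
For $h=\log\rho+G$ the stationary equation reads
\[
-Xh+\gamma\sum_b\big(T_b\partial_b^2h+T_b(\partial_bh)^2+(1-2T_b\beta_b)p_b\partial_bh\big)+\RR=0 .
\]
Differentiating it, we obtain $\LL^*s=As-\nabla\RR$. Here $A$ is the matrix \eqref{A} with $g_x=\gamma(2T_x\beta_x-1)$ on $B$ and $g_x=0$ elsewhere, and
\[
\LL^*=-X+\gamma\sum_b\big(T_b\partial_b^2+(p_b+2T_b\partial_b\log\rho)\partial_b\big)
\]
is the formal adjoint of $\LL$ in $L^2(\mu)$. The coefficients of $Q$ have compact support and $Q\ge0$, so
\begin{equation}\label{adj}
\mu(\dot Q(s))=2\mu(Q(s,\LL^*s))+2\gamma\sum_bT_b\,\mu(Q(\partial_bs))\ge2\mu(Q(s,\LL^*s)).
\end{equation}
Let $\xi$ be the rescaled components of $s$. At a base we have $s^p_b=\sigma_b$. Lemmas \ref{form} and \ref{ep} therefore give
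\[
c\,\mu(|\xi|^2)\le C\Sigma+2\mu(Q(s,\nabla\RR)).
\]
If $\xi'$ denotes the rescaled components of $\nabla\RR$, then
\[
2|Q_y(s,\nabla\RR)|\le4\varepsilon_y^{1/2}|\xi_y||\xi'_y|\le\tfrac c2|\xi_y|^2+C\varepsilon_y|\xi_y'|^2 .
\]
Since $|\nabla j_{yy'}|^2\le CZ_y^3$, the first sum in \eqref{source} contributes at most $C\DD_1$ to $\sum_y\varepsilon_y|\xi'_y|^2$. For the second sum, put $u_b=\beta_b-1/T_b$, and let $w_b\le1$ be the factor by which $s^p_b$ is rescaled. This sum contributes at most $C\delta\sum_bw_b^2u_b^2p_b^2$. Now $s_b^p=\sigma_b+u_bp_b$, so
\begin{equation}\label{vertical}
\sum_bw_b^2u_b^2p_b^2\le2|\xi|^2+2\sum_b\sigma_b^2 .
\end{equation}
We fix $\delta$ so small that the resulting multiple of $|\xi|^2$ can be absorbed. Together with Step 1 this gives $\mu(|\xi|^2)\le C\Sigma$. By Fatou's lemma the bound persists as $\bar H\to\infty$, that is, with $\tau=1$. The first assertion follows from \eqref{xizeta}.

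{\em Step 3: $\DD_2\le C\Sigma$.} If $\mu(\sigma_b^2)\ge1$, then $u_b^2\le C\mu(\sigma_b^2)$. Otherwise $\mu(|\partial_b\log\rho|)\le C$, so the density of $p_b$ is bounded by $C$. Then $|p_b|\ge c$ with probability at least $3/4$. By Proposition \ref{moments}, also $w_b\ge c$ with probability at least $3/4$. Thus $\mu(w_b^2p_b^2)\ge c$. Taking the expectation of \eqref{vertical}, we get $\sum_bu_b^2\le C\Sigma$.

{\em Step 4: $\Sigma\le C\DD$.} From $\mu(\LL G)=0$ we obtain
\[
\Sigma=\sum_{y\sim y'}(\beta_{y'}-\beta_y)\mu(j_{yy'})+\sum_bu_b\Phi_b .
\]
By \eqref{ibp}, $\Phi_b^2\le C\mu(\sigma_b^2)$. For $f=V'(q_x-q_{x'})$, integration in $p_x$ gives
\begin{equation}\label{cur}
\beta_x\,\mu(p_xf)=\mu(fs^p_x).
\end{equation}
By Step 2 and the moment bounds, $\sum_{y\sim y'}\mu(j_{yy'})^2\le C\Sigma$. Therefore $\Sigma\le C(\DD\Sigma)^{1/2}$. \qed

\noindent{\em Proof of Theorem \ref{uniform}:} Propositions \ref{moments} and \ref{fisher} give \eqref{unif}. For the plate, $\Sigma=J(1/T_W-1/T_1)$ and $\DD=|\Gamma|(T_1-T_W)^2$, which gives \eqref{plate}. \qed

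\section{Asymptotics of the stationary state of a long bar}\label{sec4}

In this section we compute the current in the bar $[1,L]\times\Omega$ for any slowly varying profile. Self-consistency is not used. Let $\nu$ be the local Gibbs measure in \eqref{tv}, and let $K$ be a primitive of the function $\kappa$, whose existence and continuity are shown in Lemma \ref{corr}.

\begin{theorem}\label{slow}
Consider profiles with values in $[T_-,T_+]$ and with $\DD=O(1/L)$. Then \eqref{tv} holds and, uniformly in $1\le n_1\le n_2\le L$,
\begin{equation}\label{integrated}
\sum_{n_1\le n<n_2}\mu(J_n)=K(\theta_{n_1})-K(\theta_{n_2})+o(1)\qquad(L\to\infty).
\end{equation}
\end{theorem}

The idea of the proof is to start the dynamics from $\nu$ and run it for a time which is a small power of $L$. In that time the current relaxes, while it feels only a short piece of the bar, on which the temperature is almost constant. We need five lemmas and some notation.

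Let $d_n$ be the largest value of $|T_b-\theta_n|$ in the sections $n$ and $n+1$, and let
\[
\II_n=\sum_{y\ {\rm in\ section}\ n}\mu\big(Z_y^{-N}|\nabla_y\log(d\mu/d\nu)|^2\big).
\]
In section $n$, the gradient of $G-\sum_m\HH_m/\theta_m$ is $O((d_{n-1}+d_n)Z_y)$. Hence Proposition \ref{fisher}, and the integration by parts used in \eqref{cur}, give
\begin{equation}\label{In}
\sum_n(d_n^2+\II_n)\le C\DD,\qquad\mu(J_n)^2\le C(\II_n+\II_{n+1}),\qquad(\mu(p_{n,\alpha}^2)-\theta_n)^2\le C\II_n .
\end{equation}

A family of laws is {\em tame} if each moment of $e_y$ is bounded, uniformly in $y$ and over the family. The invariant measures are tame by Proposition \ref{moments}. We shall also use two facts about a density $e^{-h}$ with ${\rm Hess}\,h\ge c$ \cite{BL}. It satisfies the Poincar\'e inequality with constant $1/c$, and the centered moments of its coordinates are bounded by those of a Gaussian of variance $1/c$. Since $\nu$ is even, it is tame.

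Let $\ell$ be a large parameter, and put
\[
t=\ell^{N+1},\qquad r=\lceil\ell^{N'}\rceil,
\]
where the constant $N'$ is fixed large enough for Lemmas \ref{prop} and \ref{loceq}. We write $\poly$ for a quantity bounded by $C\ell^C$. We write $\negl$, and say {\em negligible}, for a quantity which is $O(\ell^{-k})$ for every $k$. Given $n$, put $I_j=[n-jr,n+jr]$ for $j=1,2,3$, and let $f$ be $J_n$ truncated at $\pm\ell$. It is odd in the momenta, and under tame laws $J_n-f$ is negligible in $L^2$.

We denote by $P^I_s$ the semigroup of the bar $I\times\Omega$, with free ends. When all its temperatures equal $T$ we write $P_s^{I,T}$, and $\mu^I_T$ is its Gibbs measure. By hypoellipticity, these semigroups map bounded functions to smooth solutions of the backward equation. Integrations by parts involving such solutions are justified by inserting $\psi(H/\bar H)^2$ and letting $\bar H\to\infty$. Indeed $\psi(H/\bar H)$ is annihilated by $X$, and its gradient in the momenta is $O(\bar H^{-1/2})$.

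The first lemma is a propagation estimate of the type proved in \cite{MPPT}.

\begin{lemma}\label{prop}
Let $I\supset I_1$. Under a tame law, $P^I_sf-P^{I_1}_sf$ is negligible in $L^2$, uniformly in $s\le t$ and in $I$.
\end{lemma}

\pf Run the two bars with the same noise and the same initial data on $I_1$. Consider either of them, and a center $y_0$ in $I_1$. By tameness and Markov's inequality, outside an event of negligible probability we have $E_R\le\ell R^{2+\epsilon_0/2}$ at time $0$ for all the scales $R$ in $\Psi$. Then $\Psi\le\exp(C\ell^C)$ at time $0$. By Proposition \ref{moments}, $\Psi+C(t-s)$ is a nonnegative supermartingale on $[0,t]$. We apply the maximal inequality and sum over $y_0$. Outside a negligible event, all $e_y$ in $I_1$ stay below some $M=C\ell^C$ up to time $t$, in both bars. The exponent does not depend on $N'$.

Let $\Delta_j(s)$ be the largest difference between the coordinates of the two bars in the sections within distance $j$ of $n$. On the good event, $\Delta_r\le CM$ and $\Delta_j(s)\le CM\int_0^s\Delta_{j+1}$ for $j<r$. Hence
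\[
\Delta_1(s)\le CM\,\frac{(CMt)^{r-1}}{(r-1)!},
\]
which is negligible if $N'$ is large. The function $f$ is bounded by $\ell$, and its Lipschitz constant on the good event is $\poly$. \qed

The next lemma shows that a short bar at one temperature has relaxed by time $t$.

\begin{lemma}\label{relax}
$P_t^{I_3,T}f$ is negligible in $L^2(\mu^{I_3}_T)$.
\end{lemma}

\pf In this proof $\mu=\mu_T^{I_3}$. Reversing the momenta exchanges $\LL$ and $\LL^*$. We may therefore consider the solution $u$ of $\partial_su=\LL^*u$ with $u(0)=f$. It has mean zero and $|u|\le\ell$. Its gradient satisfies $(\LL^*-\partial_s)\nabla u=A\nabla u$, with $g_x=\gamma{\bf 1}_B(x)$. We use the time-dependent cutoff $\tau$. As in \eqref{adj}, Lemma \ref{form} gives
\[
\frac d{ds}\mu(Q(\nabla u))\le-c\,\mu(|\xi|^2)+C\sum_b\|\partial_bu\|^2,
\qquad\text{while}\qquad
\frac d{ds}\|u\|^2=-2\gamma T\sum_b\|\partial_bu\|^2 .
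\]
For a small constant $\eta$, the quantity $Y=\|u\|^2+\eta\,\mu(Q(\nabla u))$ thus satisfies $Y'\le-c\,\mu(|\xi|^2)$ and $Y(1)\le\ell^2$.

Let $\chi=\prod_y\psi(Z_y/\ell)$, and take $\bar H$ so large that $H\le\bar H/2$ on its support. The event $\{\chi\ne1\}$ has negligible probability, and $|\nabla\chi|\le\poly$. For $s\ge2$, the Poincar\'e inequality for $\chi u$ and \eqref{xizeta} give
\[
\|u\|^2\le C\mu(\chi^2|\nabla u|^2)+\negl\le C\ell^N\mu(|\xi|^2)+\negl .
\]
Also $Q(\nabla u)\le2|\xi|^2$. Hence $Y'\le-c\,\ell^{-N}(Y-\negl)$ for $s\ge2$, and $Y(t)$ is negligible. \qed

We next compare two sets of temperatures. We use an energy estimate, because trajectories may separate exponentially fast.

\begin{lemma}\label{pert}
Suppose that $|T_b-T|\le\eta$ on $I_3$, with $T\in[T_-,T_+]$. Then, for $s\le t$,
\[
\|P_s^{I_3}f-P_s^{I_3,T}f\|_{L^2(\mu_T^{I_3})}\le\poly\cdot\eta^{1/2}.
\]
\end{lemma}

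\pf Let $u=P_s^{I_3}f$ and $w=u-P_s^{I_3,T}f$. Both are bounded by $2\ell$. The two generators differ by $\gamma\sum_b(T_b-T)\partial_b^2$, and in $L^2(\mu_T^{I_3})$ we have
\[
(v,\partial_b^2u)=-(\partial_bv,\partial_bu)+T^{-1}(p_bv,\partial_bu).
\]
With $v=u$ we get $\frac d{ds}\|u\|^2\le\sum_b(-c\|\partial_bu\|^2+C\ell^2)$, so $\int_0^t\sum_b\|\partial_bu\|^2ds\le\poly$. With $v=w$ we get $\frac d{ds}\|w\|^2\le C\eta\sum_b(\|\partial_bu\|^2+\ell^2)$. Integrating in time gives the claim. \qed

The following lemma expresses local equilibrium. We measure it by the Hellinger distance, the $L^2$ distance between the square roots of two densities.

\begin{lemma}\label{loceq}
(a) For $I\supset I_3$, the marginals on $I_2$ of $\mu_T^I$ and $\mu_T^{I_3}$ differ negligibly in total variation.

(b) Let $I_3\subset[2,L-1]$. The marginals on $I_2$ of $\mu$ and of $\nu$ are within Hellinger distance $h_n$ of the marginal of $\mu^{I_3}_{\theta_n}$, where
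\[
h_n^2=\poly\sum_{|m-n|\le3r+1}(\II_m+d_m^2)+\negl .
\]
\end{lemma}

\pf Let $\mathcal U$ be the potential energy inside one section. The transfer operator $\mathcal T$ on $L^2(\mathbb R^\Omega)$ has the kernel
\[
\exp\Big(-\frac1T\Big[\tfrac12\mathcal U(q)+\tfrac12\mathcal U(q')+\sum_\alpha V(q_\alpha-q'_\alpha)\Big]\Big).
\]
This kernel is symmetric and strictly positive, and it is continuous in $T$ in Hilbert-Schmidt norm. Normalize $\mathcal T$ to have norm $1$. By Jentzsch's theorem, $1$ is a simple eigenvalue with a positive unit eigenfunction $\varphi$, and the rest of the spectrum lies in $[-1+c,1-c]$, uniformly for $T\in[T_-,T_+]$.

The marginal on $I_2$ depends on each end of the bar through a vector $\mathcal T^jv$ with $j\ge r$. For a free end, $v=e^{-\mathcal U/2T}$. If the adjacent section is frozen at positions of size $O(\sqrt\ell)$, then $v$ also contains the factor of the springs to that section. In both cases $\|v\|\le C$ and $(v,\varphi)\ge\exp(-C\ell^C)$, with an exponent independent of $N'$. For large $N'$, the vector $\mathcal T^jv/(v,\varphi)-\varphi$ is therefore negligible in $L^2$. This proves (a), and also the same statement for such frozen ends.

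For (b), write a configuration as $(z,z')$, where $z$ consists of the variables in $I_3$. Let $\mathcal G(z|z')$ be the conditional density of $z$ under $e^{-H/\theta_n}$, and let $g=(\rho/\mathcal G)^{1/2}$. Let $\chi=\prod\psi(Z_y/\ell)$, the product being over the columns in $I_3$. On the support of $\chi$,
\[
|\nabla_z\log g^2|\le|\nabla_z\log(d\mu/d\nu)|+\poly\sum_{|m-n|\le3r+1}d_m .
\]
Let $\bar g(z')$ be the mean of $\chi g$ under $\mathcal G(\cdot|z')$. We apply the Poincar\'e inequality to $\chi g$ and integrate over $z'$. The terms containing $\nabla_z\chi$ or $1-\chi$ are negligible by tameness. The result is
\[
\int(g-\bar g)^2\,\mathcal G\,dz\,dz'\le h_n^2 .
\]
So $\mu$ is within Hellinger distance $2h_n$ of the normalization of $\bar g^2\mathcal G$. On $I_3$, this measure is a mixture of Gibbs measures with ends frozen at positions $O(\sqrt\ell)$, and the first part of the proof applies to it. The same argument works for $\nu$, with $\II_m$ replaced by $0$. \qed

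We can now construct the correlations of the infinite bar. Let $g_m$ stand for $J_m$, or for one of the functions $k_{m,\alpha}=p_{m,\alpha}^2/T-1$ with $\alpha\in S$.

\begin{lemma}\label{corr}
The limit $C_T(g_m,s)=\lim_{I\uparrow\mathbb Z}\mu_T^I(g_mP_s^{I,T}J_0)$ exists and is continuous in $T$. For every $k$,
\begin{equation}\label{decay}
|C_T(g_m,s)|\le C_k(1+s+|m|)^{-k},\qquad\sum_mC_T(k_{m,\alpha},s)=0 .
\end{equation}
For $n=0$, $s\le t$ and $|m|\le r+1$, it differs negligibly from $\mu_T^{I_3}(g_mP_s^{I_3,T}f)$.
\end{lemma}

\pf Take $n=0$, $I\supset I_3$ and $s\le t$. By Lemma \ref{prop} we may replace $P_s^{I,T}J_0$ by $P_s^{I_1,T}f$, with a negligible error in $L^2(\mu_T^I)$. If $|m|>r+1$, the correlation then vanishes, as one sees by integrating over the momenta outside $I_1$. If $|m|\le r+1$, Lemma \ref{loceq}(a) shows that it is independent of $I$ up to a negligible error. Since $\ell$ is arbitrary, the limit exists, uniformly in $T\in[T_-,T_+]$, and the last assertion holds. Continuity in $T$ follows from Lemma \ref{pert} and the continuity of the Gibbs density.

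The same replacements and Lemma \ref{relax} show that $P_t^{I,T}J_0$ is negligible in $L^2(\mu_T^I)$. The semigroup is a contraction, so this remains true for $s\ge t$. Thus $C_T(g_m,s)$ is negligible whenever $s\ge t$ or $|m|>r+1$. Taking for $\ell$ a small power of $s+|m|$ gives the bound in \eqref{decay}. Finally, the reflection $m\mapsto1-m$ changes the sign of $J_0$. Hence $C_T(k_{m,\alpha},s)=-C_T(k_{1-m,\alpha},s)$, and the sum over $m$ vanishes. \qed

In particular \eqref{gk} converges absolutely and defines a continuous function.

\bigskip
\noindent{\em Proof of Theorem \ref{slow}:} Let $\ell=L^\epsilon$ with $\epsilon$ small. Negligible quantities are then smaller than every power of $1/L$, while the exponents in $\poly$ do not depend on $\epsilon$.

To prove \eqref{tv}, let $g=(d\mu/d\nu)^{1/2}$, and let $\chi=\prod_y\psi(Z_y/\ell)$ over the whole bar. The Poincar\'e inequality for $\chi g$ and \eqref{In} give
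\[
{\rm Var}_\nu(g)\le C\ell^N\sum_n\II_n+\negl=O(L^{-1+N\epsilon}).
\]
Since $\nu((g-1)^2)\le2\,{\rm Var}_\nu(g)$ and $\epsilon$ is arbitrary, \eqref{tv} follows.

We turn to \eqref{integrated}. By \eqref{In},
\begin{equation}\label{sums}
\max_md_m=O(L^{-1/2}),\qquad\sum_md_m=O(1),\qquad\sum_nh_n^2\le\poly/L,\qquad\sum_nh_n\le\poly .
\end{equation}
The $O(r)$ values of $n$ for which $I_3\not\subset[2,L-1]$ contribute $O(\sqrt{r/L})$ to \eqref{integrated}, again by \eqref{In}. Fix any other $n$, and write $P_s$ for the semigroup of the whole bar. As in \eqref{source}, $\LL^\dagger\nu=\RR\nu$, now with
\[
\RR=\sum_m\Big(\frac1{\theta_{m+1}}-\frac1{\theta_m}\Big)J_m+\gamma\sum_m\sum_{\alpha\in S}\Big(\frac{T_{m,\alpha}}{\theta_m}-1\Big)\Big(\frac{p_{m,\alpha}^2}{\theta_m}-1\Big).
\]
Since $\mu$ is invariant and $\nu(f)=0$,
\begin{equation}\label{duhamel}
\mu(f)=(\mu-\nu)(P_tf)+\int_0^t\nu(\RR P_sf)\,ds .
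\end{equation}
By Lemma \ref{prop} we may replace $P_sf$ by $u_s=P_s^{I_1}f$ in this identity. Put $\mu'=\mu_{\theta_n}^{I_3}$. On $I_3$ the temperatures differ from $\theta_n$ by at most $\poly\cdot L^{-1/2}$. Lemmas \ref{prop}, \ref{pert} and \ref{relax} therefore give
\begin{equation}\label{compare}
\|u_s-P_s^{I_3,\theta_n}f\|_{L^2(\mu')}\le\poly\cdot L^{-1/4},\qquad\|u_t\|_{L^2(\mu')}\le\poly\cdot L^{-1/4}.
\end{equation}

For the first term of \eqref{duhamel}, write the difference of two marginal densities as $2\sqrt{\mu'}(\sqrt\mu-\sqrt{\mu'})+(\sqrt\mu-\sqrt{\mu'})^2$, and do the same for $\nu$. By Lemma \ref{loceq}(b),
\[
|(\mu-\nu)(u_t)|\le4h_n\|u_t\|_{L^2(\mu')}+2\ell h_n^2 .
\]
By \eqref{sums} and \eqref{compare}, the sum of these terms over $n$ is at most $\poly\cdot L^{-1/4}$.

In the second term of \eqref{duhamel}, the parts of $\RR$ with $|m-n|>r+1$ contribute nothing. This is because under $\nu$ the momenta are independent centered Gaussians of variance $\theta_m$. Each remaining part has a coefficient $O(d_m)$. In it we replace, in turn, $\nu$ by $\mu'$, the function $p_{m,\alpha}^2/\theta_m$ by $p_{m,\alpha}^2/\theta_n$, and $u_s$ by $P_s^{I_3,\theta_n}f$. By Lemma \ref{loceq}(b) and \eqref{compare}, the error is at most $\poly\cdot L^{-1/4}d_m$. We then apply Lemma \ref{corr}. With $\hat C_T(g)=\int_0^\infty C_T(g,s)\,ds$, we arrive at
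\begin{equation}\label{response}
\mu(J_n)=\sum_m\Big(\frac1{\theta_{m+1}}-\frac1{\theta_m}\Big)\hat C_{\theta_n}(J_{m-n})
+\gamma\sum_{m,\alpha}\Big(\frac{T_{m,\alpha}}{\theta_m}-1\Big)\hat C_{\theta_n}(k_{m-n,\alpha})+{\rm err}_n .
\end{equation}
Here $\sum_n|{\rm err}_n|\le\poly\cdot L^{-1/4}$, which tends to $0$ if $\epsilon$ is small.

It remains to sum \eqref{response} over $n_1\le n<n_2$. We have $|\theta_n-\theta_m|=O(\sqrt{|n-m|/L})$ and $\sum_md_m=O(1)$. By continuity in $T$ and \eqref{decay}, replacing $\hat C_{\theta_n}$ by $\hat C_{\theta_m}$ changes the sum by $o(1)$. The values of $m$ within distance $5r$ of $n_1$ or $n_2$ contribute $O(\sqrt{r/L})$. The other values of $m$ outside $[n_1,n_2)$ contribute negligibly. For the remaining $m$ we may extend the sum over $n$ to $\mathbb Z$. The second term of \eqref{response} then disappears, by \eqref{decay}, and we are left with
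\[
\sum_{n_1\le m<n_2}\Big(\frac1{\theta_{m+1}}-\frac1{\theta_m}\Big)\theta_m^2\kappa(\theta_m)+o(1).
\]
The steps of $\theta$ tend to $0$ and its total variation is bounded. So this Riemann sum equals $K(\theta_{n_1})-K(\theta_{n_2})+o(1)$. \qed

\section{Properties of the conductivity and of the temperature profile}\label{sec5}

In this section we deduce Theorem \ref{main} from Theorems \ref{uniform} and \ref{slow}. We use the energy balance of a section,
\begin{equation}\label{section}
\mu(J_n)-\mu(J_{n-1})=\sum_{\alpha\in S}\Phi_{n,\alpha},
\end{equation}
where $J_0=J_L=0$. It implies that, for any numbers $\bar\beta_1,\dots,\bar\beta_L$,
\begin{equation}\label{sigma}
\Sigma=\sum_n(\bar\beta_{n+1}-\bar\beta_n)\mu(J_n)+\sum_{n,\alpha}\Big(\bar\beta_n-\frac1{T_{n,\alpha}}\Big)\Phi_{n,\alpha}.
\end{equation}

\begin{proposition}\label{positive}
$\kappa\ge c$ on $[T_-,T_+]$.
\end{proposition}

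\pf Let $T_-\le T<T'\le T_+$. Let $\bar\beta_n$ be affine in $n$, going from $1/T'$ to $1/T$, and choose $T_{n,\alpha}=1/\bar\beta_n$. Then $(T'-T)^2/L\le\DD\le C/L$. By \eqref{sigma} and Theorem \ref{slow},
\[
L\Sigma\to\Big(\frac1T-\frac1{T'}\Big)\big(K(T')-K(T)\big).
\]
The lower bound in \eqref{unif} gives $K(T')-K(T)\ge c\,(T'-T)$. \qed

The interval $[T_-,T_+]$ is arbitrary, so part (i) of Theorem \ref{main} is proved.

As in \cite{BLLO}, we find self-consistent profiles by Brouwer's theorem. We constrain the temperatures to $[T_-,T_+]$, and show afterwards that the constraint is not active. Call a profile {\em constrained} if it has values in $[T_-,T_+]$, takes the prescribed values in sections $1$ and $L$, and satisfies, for every other reservoir,
\begin{equation}\label{constrained}
\Phi_b\le0\ \text{ if }\ T_b>T_-,\qquad\Phi_b\ge0\ \text{ if }\ T_b<T_+ .
\end{equation}
Every self-consistent profile with values in $[T_-,T_+]$ is constrained.

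\begin{proposition}\label{exist}
Constrained profiles exist, and they all satisfy $\DD\le C/L$. For large $L$ they are all self-consistent.
\end{proposition}

\pf At fixed $L$, $\mu(p_b^2)$ is a continuous function of the profile. Indeed, by Proposition \ref{moments} the invariant measures are tight with uniform moments, and a limit of invariant measures is the unique invariant measure of the limiting profile. Consider the map which replaces each free temperature $T_b$ by the point of $[T_-,T_+]$ nearest to $\mu(p_b^2)$. By Brouwer's theorem it has a fixed point, and a fixed point satisfies \eqref{constrained}.

Take any constrained profile, and let $\bar\beta_n$ be affine, going from $1/T_{\rm L}$ to $1/T_{\rm R}$. By \eqref{constrained}, every term of the last sum in \eqref{sigma} is nonpositive. Hence \eqref{unif} and \eqref{In} give
\[
c\,\DD\le\Sigma\le\frac CL\sum_n|\mu(J_n)|\le C\sqrt{\DD/L}.
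\]
So $\DD\le C/L$, and Theorem \ref{slow} applies.

Suppose that, for arbitrarily large $L$, some reservoir in a section $m$ has temperature $T_+$. Then $\theta_m=T_++o(1)$. Fix $T_*$ with $\max(T_{\rm L},T_{\rm R})<T_*<T_+$. Let $n_1<m<n_2$ be the sections nearest to $m$, on either side, with $\theta_n\le T_*$. Both $\theta_{n_1}$ and $\theta_{n_2}$ tend to $T_*$. All reservoirs between these two sections have $T_b>T_-$. By \eqref{section} and \eqref{constrained}, $\mu(J_n)$ is therefore nonincreasing for $n_1\le n<n_2$. On the other hand, \eqref{integrated} and Proposition \ref{positive} give
\[
\sum_{n_1\le n<m}\mu(J_n)\to K(T_*)-K(T_+)<0,\qquad\sum_{m\le n<n_2}\mu(J_n)\to K(T_+)-K(T_*)>0 .
\]
A negative value thus precedes a positive one, which is a contradiction. The value $T_-$ is excluded in the same way. For large $L$ all temperatures lie in $(T_-,T_+)$, and \eqref{constrained} then says that $\Phi_b=0$. \qed

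\noindent{\em Proof of Theorem \ref{main}:} Part (i) was proved above, and part (ii) is contained in Proposition \ref{exist}. Consider self-consistent profiles with values in $[T_-,T_+]$. They satisfy $\DD\le C/L$, so Theorem \ref{slow} gives \eqref{tv} and, uniformly in $n$,
\[
(n-1)J=K(T_{\rm L})-K(\theta_n)+o(1).
\]
The choice $n=L$ gives the limit of $LJ$ in \eqref{fourier}. For general $n$ we then obtain
\[
K(\theta_n)=\Big(1-\frac nL\Big)K(T_{\rm L})+\frac nL\,K(T_{\rm R})+o(1)=K(T(n/L))+o(1).
\]
Since $K'\ge c$, it follows that $\theta_n-T(n/L)\to0$ uniformly in $n$. The last bound in \eqref{In} gives the same conclusion for $\mu(p_{n,\alpha}^2)$ at every site, including those in the interior of the bar. \qed

\end{document}
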